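\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,booktabs}
\usepackage[noend]{algorithmic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\dig}{\mathrm{dig}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\base}{\textbf{PointerCode}}
\newcommand{\ours}{\textbf{PointerTree}}

\title{List Recovery in Nearly Linear Time via Distributed Fingerprints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study list recovery of error-correcting codes when the input lists are long. The decoder receives $\ell$ candidate symbols for each position, and must report every message whose codeword meets the lists in an $\alpha$ fraction of the positions. Several constant-rate codes can be recovered in time nearly linear in the block length when $\ell$ is fixed, but their cost grows much faster than $\ell$. Doron and Wootters (ICALP 2022) raised the problem of obtaining a good dependence on $\ell$, and obtained one for randomized encoders and for lists derived from codewords.

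We give a Monte Carlo construction of codes whose deterministic decoder handles \emph{all} lists. For $k$-bit messages and constant $\alpha$, it runs in time $\tO(\ell k)$, which is nearly linear in the size of its input. For every fixed $\gamma>0$, the codes have rate $\Omega(\alpha)$ and output list size at most $2\ell/\alpha$, both optimal up to constant factors, with symbols of $O(k^\gamma\log \ell)$ bits. At rate $1/\polylog(k)$, the same list size and running time are achieved over an alphabet of size $\poly(\ell\log k)$. The codes are nonlinear, as they must be at constant rate, and the decoder needs no algebraic list-decoding algorithm.
\end{abstract}

\section{Introduction}

List recovery is a basic decoding task. It is the outer step in list decoding concatenated codes~\cite{GI01}, and it underlies constructions of condensers~\cite{GUV09}, group testing schemes~\cite{NPR11} and sparse recovery algorithms~\cite{NPR12,GLPS17}. In the algorithmic applications, many objects are encoded at once and their symbols arrive without labels, so each position offers a long list of candidates. Can the objects be reassembled in about the time that it takes to read these lists?

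\begin{definition}[Code]
A code is a map $C:\zo^k\to(\zo^b)^n$. It has message length $k$, symbol length $b$, block length $n$ and rate $k/(nb)$.
\end{definition}

\begin{definition}[List Recovery]
A word $c\in(\zo^b)^n$ has \emph{agreement} $\alpha$ with lists $S_1,\dots,S_n\subseteq\zo^b$ if $c_j\in S_j$ for at least $\alpha n$ positions $j$. A code $C$ is $(\alpha,\ell,L)$-list recoverable if, for all lists of size at most $\ell$, at most $L$ messages $x$ are such that $C(x)$ has agreement $\alpha$. A list recovery algorithm finds these messages.
\end{definition}

For constant $\alpha$, a random code has constant rate, symbol length $O(\log\ell)$ and $L=O(\ell)$, but no efficient decoder is known for it (see the survey~\cite{RV25}). Full lists occupy $\ell nb\ge\ell k$ bits, and the output can occupy $\Omega(\ell k)$ bits, so the natural target for the running time is $\tO(\ell k)$. Repeating the message a constant number of times meets this target trivially. The problem is to meet it with symbols much shorter than the message.

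Algebraic decoders fall well short when $\ell$ is large. The Guruswami--Sudan algorithm~\cite{GS99} requires rate $O(1/\ell)$. Parvaresh--Vardy codes~\cite{PV05,GUV09} are recovered in time $\poly(\ell,k)$, but at inverse polynomial rate. Folded Reed--Solomon codes have constant rate. However, their original decoder~\cite{GR08} takes time $k^{O(\log\ell)}$, and the linear-algebraic decoders~\cite{GW13,KRSW18} need symbols of more than $\ell$ bits, so that even their input has more than $\ell^2$ bits. The algorithms that are nearly linear in the block length~\cite{HW15,HRW17,GHKS24,ST25,Cap26} are designed for fixed $\ell$.

\begin{quote}
\textbf{Research Question:} Are there constant-rate codes that can be list recovered from worst-case lists, with errors, in time nearly linear in $\ell$?
\end{quote}

A second line of work obtains a good dependence on $\ell$ by restricting the lists. Doron and Wootters~\cite{DW22}, who put forward the goal of efficiency in $\ell$, allow a randomized encoder and take the lists to be derived from unions of codewords. The sketches of~\cite{GLPS17,LNNT16} solve related problems in which the lists arise from hashing a signal. These methods reassemble an object by following short names from one position to another. A worst-case list can contain many impostors for each name of a codeword. Overcoming this obstacle is the heart of our Research Question.

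\subsection{Our Contributions}

We answer the question affirmatively, in two steps.

First, we design \base{} (Theorem~\ref{thm:base}), a constant-rate code with symbols of $O(\sqrt{k\log\ell})$ bits that is recovered in time $\tO(\ell k)$. Each position stores a piece of the message, together with a short fingerprint of every piece. The decoder cannot prevent collisions among fingerprints. Instead, it awards each fingerprint to a single candidate piece, in such a way that \emph{every} candidate wins almost all of its fingerprints. After this, one correct symbol typically leads to almost the whole codeword.

Second, we apply \base{} recursively to its own symbols, and obtain \ours{} (Theorem~\ref{thm:main}). For every $\alpha$ and $\gamma$, this code has rate $\alpha\gamma^{O(1)}$ and output list size at most $2\ell/\alpha$. For constant $\alpha$ its symbols have $O(k^\gamma\log(\ell/\gamma))$ bits, and its decoder runs in time $\tO(\ell k)\gamma^{-O(1)}$. Table~\ref{tab:compare} shows the two ends of this trade-off. To our knowledge, no earlier family with constant rate and unbounded block length could be recovered from worst-case lists and a constant fraction of errors even in time $\ell^{2-\Omega(1)}\poly(k)$.

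The result has limits. The code is sampled at random, and its description has $\tO(\ell k)$ bits. Its rate is a small constant fraction of capacity. We do not obtain constant rate and alphabet size $\poly(\ell)$ simultaneously. Nor do we obtain an alphabet of size close to $\ell$, which applications to heavy hitters would require.

\begin{table}[t]
\centering\small
\begin{tabular}{lcccc}
\toprule
Code & Rate & Symbol length & Output list & Recovery time\\
\midrule
\ours{}, fixed $\gamma$ & $\Omega(1)$ & $O(k^\gamma\log\ell)$ & $O(\ell)$ & $\tO(\ell k)$\\
\ours{}, small alphabet & $1/\polylog(k)$ & $O(\log\ell+\log\log k)$ & $O(\ell)$ & $\tO(\ell k)$\\
\midrule
Reed--Solomon~\cite{GS99} & $\Theta(1/\ell)$ & $O(\log(\ell k))$ & $O(\ell)$ & $\poly(\ell,k)$\\
Parvaresh--Vardy~\cite{PV05,GUV09} & $1/\poly(k)$ & $O(\log(\ell k))$ & $O(\ell)$ & $\poly(\ell,k)$\\
Folded RS~\cite{GR08} & $\Omega(1)$ & $O(\log\ell\cdot\log k)$ & $k^{O(\log\ell)}$ & $k^{O(\log\ell)}$\\
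Folded RS, subcodes~\cite{GW13,BCC26} & $\Omega(1)$ & $\Omega(\ell)$ & $\poly(\ell)$ & $\Omega(\ell^2)$\\
Random code & $\Omega(1)$ & $O(\log\ell)$ & $O(\ell)$ & exhaustive search\\
\bottomrule
\end{tabular}
\caption{List recovery from worst-case lists of size $\ell\ge2$, for $k$-bit messages and constant agreement. The algebraic codes are explicit; ours are Monte Carlo.}
\label{tab:compare}
\end{table}

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$ and $\log=\log_2$. Running times refer to a random access machine.

\subsection{Polynomials and Expanders}

Our algorithms use three standard tools.

\begin{fact}[Reed--Solomon codes~\cite{Gao03,vzGG13}]\label{fact:rs}
Let $m$ be even, and fix $m$ distinct points of a finite field $\F$. Let $\RS\subseteq\F^m$ consist of the evaluations at these points of the polynomials of degree less than $m/2$. Each word is within Hamming distance $m/4$ of at most one codeword. That codeword and its polynomial can be found, or shown not to exist, deterministically with $m\cdot\polylog(m)$ field operations. The same bound holds for evaluating any polynomial of degree less than $m$ at $m$ points.
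\end{fact}

\begin{fact}[Polynomial hashing~\cite{WC81,vzGG13}]\label{fact:hash}
Let $s\le M$ and $D\le2^M$. There is a $D$-wise independent distribution on functions $\zo^s\to\zo^M$, with uniform marginals, whose members are described by $O(DM)$ random bits. A member can be evaluated on any $N$ inputs in total time $(N+D)M\cdot\polylog(DM)$.
\end{fact}

For Fact~\ref{fact:hash}, one truncates the values of a random polynomial of degree less than $D$ over $\F_2[X]/(X^{2\cdot3^a}+X^{3^a}+1)$, where $M\le2\cdot3^a\le3M$, and uses fast multipoint evaluation.

\begin{fact}[Ramanujan graphs~\cite{MSS15,Coh16}]\label{fact:ram}
For all $N\ge2$ and $d\ge3$, one can construct deterministically, in time $\poly(N,d)$, a $d$-regular bipartite multigraph with $N$ vertices on each side whose biadjacency matrix has second singular value at most $2\sqrt{d-1}$.
\end{fact}

\subsection{Lower Bounds}

The following bounds show which of our parameters could be improved. The first two are folklore. The third is a simple instance of the product-set argument of~\cite{CZ25,LS25}.

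\begin{fact}\label{fact:lower}
Let $C:\zo^k\to(\zo^b)^n$ be $(\alpha,\ell,L)$-list recoverable, with rate $R\le1$, and let $a=\lceil\alpha n\rceil$.
\begin{enumerate}
\item $R\le\alpha+1/n+(\log L)/(nb)$.
\item $L\ge\min\{2^k,\lfloor\ell n/a\rfloor\}$.
\item Suppose that $C$ is $\F_2$-linear and $b\le k/4$, and let $g=\lceil4/R\rceil$. If $\ell=2^{(g-1)i}$ for a positive integer $i\le k/(2g)$, then $L\ge\ell^{1+R/4}$.
\end{enumerate}
\end{fact}

Thus rate $\Theta(\alpha)$ and list size $\Theta(\ell/\alpha)$ are best possible for long codes. Moreover, a linear code of constant rate cannot even write down its output in time nearly linear in $\ell$. The proof is in Appendix~\ref{app:prelim}.

\section{Pointer Code}\label{sec:base}

This section constructs a code whose symbols are roughly the square root of the message in length. Within the section, $\tO$ hides factors polynomial in $\lambda$ and $\log K$.

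\begin{thm}[\base]\label{thm:base}
Let $\ell,\lambda,K$ be positive integers with $K\ge\lambda\ge2\log\ell+20$. In time $\tO(\ell K)$ one can sample a code $B:\zo^K\to(\zo^{b})^m$, where $m\ge2$ and $b$ depend only on $K$ and $\lambda$, and
\[
\lambda\le b\le2^{12}\sqrt{K\lambda},\qquad K\le mb\le2^{23}K.
\]
Any $N$ messages can be encoded in total time $\tO((N+\ell)K)$. With probability at least $1-2^{1-\lambda}$ over the choice of $B$, the following holds for every $\ell'\le\ell$ and all lists of size at most $\ell'$. Algorithm~\ref{algo:base}, which is deterministic, runs in time $\tO(\ell K)$ and returns at most $2\ell'$ messages, among them every $x$ such that $B(x)$ has agreement $7/8$ with the lists.
\end{thm}

\subsection{The Construction}

\textbf{Parameters.} Set
\[
h=\sqrt{K\lambda},\qquad m=2\lceil1024h/\lambda\rceil,\qquad w=\lceil\log(128h)\rceil,\qquad t=\lceil h/w\rceil,\qquad s=tw.
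\]
Since $h\ge\lambda\ge20$, we have $w\le h$, and therefore
\begin{equation}\label{eq:params}
h\le s\le2h,\qquad 2048h\le m\lambda\le2050h.
\end{equation}
Let $\F$ be the field with $2^w$ elements; it can be constructed deterministically in time $\poly(w)$~\cite{Sho90}. It has at least $128h\ge\max\{m,2t\}$ elements. Let $\RS\subseteq\F^m$ be as in Fact~\ref{fact:rs}.

\medskip\noindent
\textbf{Payloads.} By~\eqref{eq:params}, $ms/2\ge K$. Pad the message $x$ with zeros to $ms/2$ bits, read it as $t$ polynomials over $\F$ of degree less than $m/2$, and encode each polynomial with $\RS$. This gives a $t\times m$ array whose rows lie in $\RS$. Its $u$-th column $p_u\in\F^t$, a string of $s$ bits, is the \emph{payload} of position $u$.

\medskip\noindent
\textbf{Fingerprints.} Draw an $\ell$-wise independent function
\[
F=(F_1,\dots,F_m):\zo^s\to(\zo^\lambda)^m
\]
from Fact~\ref{fact:hash}. Position $v$ stores its own payload, and the $v$-th fingerprint of every payload:
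\[
B(x)_v=\big(p_v;\ F_v(p_1),\dots,F_v(p_m)\big).
\]
The symbol length is $b=s+m\lambda$. One fingerprint is much shorter than a payload, but the $m$ fingerprints of a payload are together at least $1024$ times longer than it. This is what limits the collisions that an adversary can arrange.

\medskip\noindent
\textbf{Owners.} Let $P_u$ be the set of payloads that occur in the list $S_u$. The decoder builds a partial map $\own_u:[m]\times\zo^\lambda\to P_u$. It treats the $u$-th fingerprint $y_u$ of a symbol in $S_v$ as a pointer to the payload $\own_u(v,y_u)$.

\medskip\noindent
\textbf{Digests.} Following all $m$ pointers of a symbol and decoding the payloads would cost about $K$ for each of the $\ell m$ symbols, which is too slow. The decoder therefore works first with short linear images of the payloads. For $p\in\F^t$ and $z\in\F$, let $p[z]=\sum_{i=1}^t p(i)z^{i-1}$. Given $z_1,\dots,z_r\in\F$, the \emph{digest} of $p$ is
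\[
\dig(p)=(p[z_1],\dots,p[z_r])\in\F^r.
\]
For the payloads of a message, the $r\times m$ array with columns $\dig(p_1),\dots,\dig(p_m)$ has all its rows in $\RS$, because they are linear combinations of the rows of the payload array.

To \emph{correct} an array is to replace each row by the codeword of $\RS$ within distance $m/4$ of it. The correction fails if some row has no such codeword.

\begin{algorithm}[ht]
\caption{Recovery for \base}\label{algo:base}
\begin{algorithmic}[1]
\REQUIRE Lists $S_1,\dots,S_m$.
\STATE For each $u\in[m]$, form $P_u$ and compute $\own_u$ (Lemma~\ref{lem:own}).
\STATE Choose $z_1,\dots,z_r$ so that $\dig$ is injective on every $P_u$ (Lemma~\ref{lem:dig}).
\FOR{each $v\in[m]$ and each $(p;y_1,\dots,y_m)\in S_v$}
\STATE Form the $r\times m$ array whose $u$-th column is $\dig(\own_u(v,y_u))$, or zero if that is undefined.
\STATE Correct the array. On success, cast one vote for the corrected array.
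\ENDFOR
\FOR{each array $Z$ with at least $m/2$ votes}
\STATE Form the $t\times m$ array whose $u$-th column is the member of $P_u$ with digest equal to the $u$-th column of $Z$, or zero if there is none.
\STATE Correct the array. On success, output the first $K$ bits of the padded message that it encodes.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

The analysis uses a single property of $F$, namely lossless expansion.

\begin{definition}[Expansion]
A function $F=(F_1,\dots,F_m):\zo^s\to(\zo^\lambda)^m$ is $(D,\eps)$-\emph{expanding} if every $P\subseteq\zo^s$ with $|P|\le D$ satisfies $\sum_{v=1}^m|F_v(P)|\ge(1-\eps)m|P|$.
\end{definition}

\begin{lemma}\label{lem:expand}
Let $s,m,\lambda,D$ be positive integers and $\eps\in(0,1)$, with $\eps m\lambda\ge4s$ and $2^{\lambda/2}\ge eD/\eps$. A $D$-wise independent $F:\zo^s\to(\zo^\lambda)^m$ with uniform marginals is $(D,\eps)$-expanding with probability at least $1-2^{1-s}$.
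\end{lemma}

Expansion bounds collisions only on average. A particular member of $P$ may still share every one of its fingerprints with other members. The next lemma gives a guarantee for each member, and it is the reason that the decoder handles worst-case lists.

\begin{lemma}[Ownership]\label{lem:own}
Let $F$ be $(\ell,\eps)$-expanding and let $|P|\le\ell$. Given the values of $F$ on $P$, one can compute deterministically, in time $\tO(\ell m)$, a partial map $\own:[m]\times\zo^\lambda\to P$ such that every $p\in P$ satisfies
\[
\own(v,F_v(p))=p\quad\text{for all but at most $4\eps m$ indices $v\in[m]$.}
\]
\end{lemma}

\begin{lemma}[Digests]\label{lem:dig}
Given $P_1,\dots,P_m\subseteq\F^t$, each of size at most $\ell$, one can find deterministically, in time $\tO(\ell ms)$, points $z_1,\dots,z_r$ with $r=\lceil\log(m\ell^2)\rceil$ such that $\dig$ is injective on every $P_u$. All digests are computed within the same time.
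\end{lemma}

We first derive the theorem, and then prove Lemma~\ref{lem:own}. Lemmas~\ref{lem:expand} and~\ref{lem:dig} are proved in Appendix~\ref{app:base}.

\begin{proof}[Proof of Theorem~\ref{thm:base}]
By~\eqref{eq:params}, $\lambda\le b\le2052h$ and $K\le ms\le mb\le2050\cdot2052K$, which gives the stated bounds.

Let $\eps=1/256$. Then $\eps m\lambda\ge8h\ge4s$ and $2^{\lambda/2}\ge1024\ell\ge e\ell/\eps$. By Lemma~\ref{lem:expand}, $F$ is $(\ell,\eps)$-expanding except with probability $2^{1-s}\le2^{1-\lambda}$. Assume that it is. The rest of the argument is deterministic and applies to all lists.

\emph{Output size.} At most $\ell'm$ votes are cast, so at most $2\ell'$ arrays receive $m/2$ votes. Each yields at most one message.

\emph{Completeness.} Let $x$ have payloads $p_1,\dots,p_m$, and suppose that $A=\{u:B(x)_u\in S_u\}$ has size at least $7m/8$. For $u\in A$ we have $p_u\in P_u$. Call $(u,v)\in A\times[m]$ \emph{broken} unless $\own_u(v,F_v(p_u))=p_u$. By Lemma~\ref{lem:own}, each $u\in A$ is in at most $m/64$ broken pairs, so there are at most $m^2/64$ of them. Hence at most $m/4$ indices $v$ have more than $m/16$ broken pairs $(u,v)$. Call the remaining members of $A$ \emph{good}. There are at least $7m/8-m/4>m/2$ good indices.

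Let $Z_x$ be the array with columns $\dig(p_1),\dots,\dig(p_m)$. For a good $v$, the symbol $B(x)_v$ lies in $S_v$, and the array that it produces in line~4 can differ from $Z_x$ in column $u$ only if $u\notin A$ or $(u,v)$ is broken. These are at most $m/8+m/16<m/4$ columns. The rows of $Z_x$ lie in $\RS$, so this symbol votes for $Z_x$. Thus $Z_x$ receives more than $m/2$ votes.

When line~7 processes $Z_x$, injectivity of the digest ensures that column $u$ is $p_u$ for every $u\in A$. At most $m/8$ columns are wrong, so line~8 outputs $x$.

\emph{Running time.} Both $m^2\lambda$ and $ms$ are $O(K)$. By Fact~\ref{fact:hash}, evaluating $F$ on one set $P_u$ takes time $\tO(\ell m\lambda)$. Together with Lemmas~\ref{lem:own} and~\ref{lem:dig}, lines~1--2 take time $\tO(\ell K)$. Store the maps $\own_u$ as sorted tables of references to payloads and their digests. Then each of the at most $\ell m$ executions of lines~4--5 performs $m$ lookups and $r$ Reed--Solomon decodings, in time $\tO(m)$. The votes have $\tO(m)$ bits each and are counted by sorting, in time $\tO(\ell m^2)$. Each of the at most $2\ell$ executions of lines~7--8 takes time $\tO(ms)$. The total is $\tO(\ell K)$.

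Encoding $N$ messages requires $Nt$ Reed--Solomon encodings and $Nm$ evaluations of $F$, which take time $\tO(Nms+(Nm+\ell)m\lambda)=\tO((N+\ell)K)$. Sampling $F$ requires $O(\ell m\lambda)$ random bits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:own}]
Start with $Q=P$ and proceed in rounds. In a round, call $(v,p)\in[m]\times Q$ \emph{private} if no other member of $Q$ has the same value under $F_v$. Let $U$ be the number of private pairs. Every value that is not private is taken at least twice, so
\[
(1-\eps)m|Q|\le\sum_{v=1}^m|F_v(Q)|\le U+\frac{m|Q|-U}{2}.
\]
Hence at most $2\eps m|Q|$ pairs are not private, and at least half of the members of $Q$ are in at most $4\eps m$ such pairs. For each of these members $p$, set $\own(v,F_v(p))=p$ for all of its private pairs $(v,p)$. Then remove all these members from $Q$.

No entry is assigned twice. When $(v,y)$ is assigned to $p$, no other member of the current $Q$ has $F_v$-value $y$, and $p$ leaves $Q$ at the end of the round. So every member keeps the entries that it received, which proves the guarantee. There are at most $\log\ell+1$ rounds, and each is implemented by sorting $m$ sequences of at most $\ell$ fingerprints.
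\end{proof}

\subsection{Comparison With Previous Approaches}

The layout of a codeword comes from Krawczyk's distributed fingerprints~\cite{Kra93}, where fragments of a file are stored along with hashes of the fragments. That scheme relies on collision-resistant hashing against a computationally bounded adversary. Our adversary is unbounded and knows $F$, so collisions do occur, and ownership takes the place of collision resistance.

The idea that a lossless condenser lets a short random fingerprint identify any member of a list of suspects is due to Bauwens and Zimand~\cite{BZ19}, in the setting of compression. Lemma~\ref{lem:own} is an offline version of their invertible functions, proved by the usual peeling of unique neighbors. We use it at every position at once, with a different fingerprint stored at each position, so that the encoder needs no randomness.

Linking pieces through short names appears in~\cite{GLPS17,LNNT16}. Those algorithms need the names of an item to be mostly isolated, and they reassemble it through an expander graph. We need no isolation, and we reassemble a codeword in a single step. The price is a longer symbol, which the next section reduces.

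\section{Recursive Pointer Code}\label{sec:main}

We now shorten the symbols, lower the required agreement, and reduce the output list. Here $\tO$ hides factors polylogarithmic in $\ell$, $k$, $1/\alpha$, $1/\beta$ and $1/\gamma$. All implicit constants are absolute.

\begin{thm}[\ours]\label{thm:main}
Let $k,\ell$ be positive integers, let $\alpha,\beta\in(0,1]$, and let $\gamma\in(0,1/2]$. In time $\ell\cdot\poly(k/(\alpha\gamma),\log(2\ell/\beta))$ one can sample a code $C:\zo^k\to(\zo^b)^n$ with rate at least $\alpha\gamma^{O(1)}$ and symbol length
\[
b=O\Big(\frac{k^\gamma}{\alpha}\cdot\log\frac{2\ell}{\alpha\beta\gamma}\Big).
\]
With probability at least $1-\beta$, the code is $(\alpha,\ell,2\ell/\alpha)$-list recoverable, and a deterministic algorithm performs list recovery, for all lists of size at most $\ell$, in time
\[
\tO(\ell k)\cdot\alpha^{-2}\gamma^{-O(1)}.
\]
Any $\ell$ messages can be encoded within the same time.
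\end{thm}

A fixed $\gamma$ gives rate $\Omega(\alpha)$. The choice $\gamma=1/\log(4k)$ makes $k^\gamma\le2$ and gives the following.

\begin{corollary}[Small Alphabet]
For constant $\alpha$ and $\beta$, and all $k$ and $\ell$, one can sample a code of rate $1/\polylog(4k)$ over an alphabet of size $(\ell\log(4k))^{O(1)}$ that, with probability at least $1-\beta$, is $(\alpha,\ell,2\ell/\alpha)$-list recoverable in deterministic time $\tO(\ell k)$.
\end{corollary}

\subsection{\ours}

\textbf{Spreading.} Concatenating codes reduces the fraction of errors that can be tolerated. We restore it after every stage with the construction of Alon, Bruck, Naor, Naor and Roth~\cite{ABNNR92}. Place a word of $N$ symbols on the left side of the graph of Fact~\ref{fact:ram}. Its $d$-\emph{spread} is the word of $N$ symbols in which each right vertex holds the $d$ symbols at the other ends of its edges, in a fixed order.

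\begin{lemma}\label{lem:spread}
Let $\alpha'\in(0,1]$ and $d\ge256/\alpha'$. Lists of size at most $\ell'$ for the spread can be converted, in time nearly linear in their size, into lists of size at most $d\ell'$ for the original word. Every word whose $d$-spread has agreement $\alpha'$ with the former lists has agreement $63/64$ with the latter.
\end{lemma}

The short proof is in Appendix~\ref{app:main}.

\medskip\noindent
\textbf{Parameters.} The code has $J=\lceil\log(1/\gamma)\rceil$ stages. Let $\alpha_J=\alpha$, and $\alpha_i=7/8$ for $0\le i<J$. For $i\in[J]$, let $d_i=\lceil256/\alpha_i\rceil$. Define list sizes by
\[
\ell_J=\ell,\qquad\ell_{i-1}=2d_i\ell_i.
\]
Since $d_i=293$ for $i<J$, and $256/\alpha\le d_J\le257/\alpha$, we have
\begin{equation}\label{eq:ell0}
512\,\ell/\alpha\le\ell_0\le2^{10J}\ell/\alpha.
\end{equation}
Set $\lambda=\lceil2\log(\ell_0/\beta)\rceil+20$, which is $O(\log(2\ell/(\alpha\beta\gamma)))$. If $k<\lambda$, the identity code with one symbol satisfies Theorem~\ref{thm:main}. We therefore assume $k\ge\lambda$.

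\medskip\noindent
\textbf{Stages.} The encoder computes words $x^{(0)},\dots,x^{(J)}$, where $x^{(i)}$ has $N_i$ symbols of $b_i$ bits. The word $x^{(0)}$ is the message, viewed as one symbol, so $N_0=1$ and $b_0=k$.

For $i\in[J]$, sample a code $B_i$ from Theorem~\ref{thm:base}, with message length $b_{i-1}$, list size $\ell_0$ and fingerprint length $\lambda$. This is legitimate, because all symbol lengths are at least $\lambda$. Let $m_i$ be its block length. Apply $B_i$ to every symbol of $x^{(i-1)}$, producing $N_{i-1}$ blocks of $m_i$ symbols each. The word $x^{(i)}$ is the $d_i$-spread of the resulting word of $N_i=N_{i-1}m_i$ symbols.

\medskip\noindent
\textbf{Final Hash.} Let $n=N_J$ and $D=\lfloor2\ell/\alpha\rfloor+1$. Draw a $D$-wise independent function $G:\zo^k\to(\zo^{b_J})^n$ from Fact~\ref{fact:hash}, and define
\[
C(x)_j=\big(x^{(J)}_j,\ G_j(x)\big),\qquad j\in[n].
\]
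Thus $b=2b_J$. The sole purpose of $G$ is to keep the output list short.

\medskip\noindent
\textbf{Recovery.} Delete the $G$ component from every listed symbol, obtaining lists for $x^{(J)}$. For $i=J,\dots,1$, apply Lemma~\ref{lem:spread} to the lists for $x^{(i)}$, and run Algorithm~\ref{algo:base} on each of the $N_{i-1}$ blocks. The outputs are the lists for $x^{(i-1)}$. Finally, encode every message in the single list for $x^{(0)}$, and return those whose codewords have agreement $\alpha$ with the original lists.

\subsection{Analysis}

The correctness of the recovery rests on the following invariant.

\begin{lemma}\label{lem:invariant}
Suppose that $B_1,\dots,B_J$ all have the recovery guarantee of Theorem~\ref{thm:base}. For each $0\le i\le J$, the lists computed for stage $i$ have size at most $\ell_i$. If $C(x)$ has agreement $\alpha$ with the input, then $x^{(i)}$ has agreement $\alpha_i$ with these lists.
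\end{lemma}

\begin{proof}
The claim holds for $i=J$. Suppose that it holds for some $i\ge1$. Lemma~\ref{lem:spread} produces lists of size at most $d_i\ell_i\le\ell_0$, which miss the correct symbol in at most $N_i/64$ positions. Hence at most $N_{i-1}/8$ blocks contain more than $m_i/8$ such positions. In every other block, Algorithm~\ref{algo:base} outputs the corresponding symbol of $x^{(i-1)}$. In every block, it outputs at most $2d_i\ell_i=\ell_{i-1}$ candidates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Symbol length.} Theorem~\ref{thm:base} gives $b_i\le2^{12}d_i\sqrt{b_{i-1}\lambda}$. For $i<J$ we have $d_i\le2^9$, so by induction
\[
b_i\le2^{42}\lambda\,(k/\lambda)^{2^{-i}}.
\]
One more step gives $b_J=O(\alpha^{-1}\lambda(k/\lambda)^{2^{-J}})$. Since $2^{-J}\le\gamma$, the bound on $b$ follows. Also $b_J\ge d_J\lambda\ge2\lambda$.

\emph{Rate.} Let $T_i=N_ib_i$. Theorem~\ref{thm:base} gives $d_iT_{i-1}\le T_i\le2^{23}d_iT_{i-1}$, so
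\begin{equation}\label{eq:total}
256\,k/\alpha\le T_J\le2^{32J}k/\alpha.
\end{equation}
As $2^J\le2/\gamma$ and $\gamma\le1/2$, the rate $k/(2T_J)$ is at least $\alpha\gamma^{O(1)}$.

\emph{Failure probability.} Apply Lemma~\ref{lem:expand} to $G$, with input length $k$, with $n$ outputs of $b_J$ bits, and with $\eps=\alpha/2$. The first hypothesis holds because $\eps nb_J=\alpha T_J/2\ge4k$ by~\eqref{eq:total}. The second holds because, by~\eqref{eq:ell0} and $D\le3\ell/\alpha$,
\[
2^{b_J/2}\ge2^\lambda\ge2^{20}\ell^2/\alpha^2\ge2eD/\alpha.
\]
So $G$ is $(D,\alpha/2)$-expanding except with probability $2^{1-k}\le2^{1-\lambda}$. Each $B_i$ fails with probability at most $2^{1-\lambda}$. Since $J+1\le\ell_0$, the total is at most $(J+1)2^{1-\lambda}\le\beta$. Assume from now on that no failure occurs.

\emph{List size.} Suppose that a set $P$ of $D$ messages all have agreement $\alpha$ with some lists of size at most $\ell$. Let $a_j$ of them agree at position $j$. These $a_j$ messages take at most $\ell$ values under $G_j$, so $|G_j(P)|\le\ell+D-a_j$. Since $\sum_ja_j\ge\alpha nD$ and $\ell<\alpha D/2$,
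\[
\sum_{j=1}^n|G_j(P)|\le n\ell+nD-\alpha nD<(1-\alpha/2)\,nD.
\]
This contradicts the expansion of $G$. Hence at most $D-1\le2\ell/\alpha$ messages have agreement $\alpha$.

\emph{Correctness.} Since $N_0=1$, Lemma~\ref{lem:invariant} shows that the list for $x^{(0)}$ contains every message with agreement $\alpha$. The final check removes all other candidates.

\emph{Running time.} At stage $i$, Algorithm~\ref{algo:base} is run $N_{i-1}$ times, at cost $\tO(\ell_0b_{i-1})$ each. With Lemma~\ref{lem:spread}, the stage takes time $\tO(\ell_0T_i)$. By Theorem~\ref{thm:base} and Fact~\ref{fact:hash}, any $\ell_0$ messages can be encoded under $C$ in time $\tO(\ell_0T_J)$. Their agreements can be computed by sorting within the same time. By~\eqref{eq:ell0} and~\eqref{eq:total}, the total is
\[
\tO(\ell_0T_J)=\tO(\ell k)\cdot\alpha^{-2}\gamma^{-O(1)}.
\]
Sampling the hash functions costs no more than this, and the $J$ graphs are built in time $\poly(T_J)$.
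\end{proof}

\subsection{Comparison With Previous Approaches}

Ngo, Porat and Rudra~\cite{NPR11,NPR12} concatenate list-recoverable codes recursively to obtain fast decoders for group testing and compressed sensing. Guruswami and Indyk~\cite{GI01} use expander graphs to turn list recovery from few errors into decoding from many errors. We use both techniques in their standard form.

The gain comes from the code being iterated. One stage of \base{} takes the square root of the symbol length, measured in units of $\lambda$. It loses only a constant factor in rate and in list size, and its running time is nearly linear in its input. A stage that raised $\ell$ to a fixed power greater than one, as in Fact~\ref{fact:lower}, would destroy the dependence on $\ell$ immediately.

\section{Related Work}

\textbf{Fast list recovery for fixed $\ell$.} Hemenway and Wootters~\cite{HW15} gave linear-time algorithms for high-rate expander codes. Hemenway, Ron-Zewi and Wootters~\cite{HRW17} reached capacity in almost linear time using tensor codes. Nearly linear time is now known for folded Reed--Solomon and multiplicity codes~\cite{GHKS24}, and for expander-based codes~\cite{ST25}. Fathollahi, Ron-Zewi and Wootters~\cite{FRW26} also reduce the space. When $\ell$ is constant, these works achieve much better rates than ours. They do not aim at a nearly linear dependence on $\ell$.

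\medskip\noindent
\textbf{Output list size.} Linear codes near capacity have output lists of size a large power of $\ell$~\cite{CZ25,LS25}. Recent explicit constructions achieve list size $\poly(\ell/\eps)$ at distance $\eps$ from capacity~\cite{BCC26}, and nearly optimal list size, with decoding in nearly linear time when $\ell$ and $\eps$ are fixed~\cite{Cap26}. Our list size is within a factor of about two of the lower bound, for codes that are not explicit and have rate well below capacity.

\medskip\noindent
\textbf{Long input lists.} Parvaresh--Vardy codes give explicit lossless expanders~\cite{GUV09}, and hence list size close to $\ell$, at inverse polynomial rate. Decoders that are nearly linear in the sparsity are known for heavy hitters~\cite{LNNT16} and for group testing~\cite{CN20}. The closest work in aim is that of Doron and Wootters~\cite{DW22}. Theorem~\ref{thm:main} removes both of their relaxations, the randomized encoder and the restriction on the lists, although our alphabet is too large for their streaming application.

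\appendix
\section*{Supplementary Material}

Appendix~\ref{app:prelim} proves the lower bounds. Appendices~\ref{app:base} and~\ref{app:main} prove the lemmas deferred from Sections~\ref{sec:base} and~\ref{sec:main}.

\section{Proofs For Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Fact~\ref{fact:lower}]
(1) At least $2^{k-ab}$ messages share their first $a$ symbols, so $k\le ab+\log L$. Divide by $nb$.

(2) Take $\min\{2^k,\lfloor\ell n/a\rfloor\}$ messages. Going around the positions cyclically, assign the next $a$ positions to each message, and put its symbols into the lists at those positions. No list receives more than $\ell$ symbols, and each message has agreement $\alpha$.

(3) Since $\lfloor k/(2b)\rfloor\ge k/(4b)$, the positions can be split into $g$ groups, possibly empty, each holding at most $k/2$ bits. For each group, the messages whose codewords vanish on it form a subspace of dimension at least $k/2\ge gi$. We can therefore choose, one group at a time, an $i$-dimensional subspace of each of these, so that the sum $W$ of the chosen subspaces is direct. At every position one summand vanishes, so $C(W)$ takes at most $2^{(g-1)i}=\ell$ values there. Taking these values as the lists gives
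\[
L\ge|W|=\ell^{1+1/(g-1)}\ge\ell^{1+R/4}.\qedhere
\]
\end{proof}

\section{Proofs For Section~\ref{sec:base}}\label{app:base}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Fix a set $P$ of size $a$, where $1\le a\le D$. The $ma$ strings $F_v(p)$, for $v\in[m]$ and $p\in P$, are independent and uniform. Reveal them in a fixed order, and call a string a \emph{repeat} if it equals an earlier string with the same index $v$. Whatever has been revealed so far, the next string is a repeat with probability at most $D/2^\lambda$.

The number of repeats is $ma-\sum_v|F_v(P)|$. So if $P$ violates expansion, there are at least $j=\lceil\eps ma\rceil$ repeats. This has probability at most
\[
\binom{ma}{j}\Big(\frac{D}{2^\lambda}\Big)^j\le\Big(\frac{eD}{\eps2^\lambda}\Big)^j\le2^{-\lambda j/2}\le2^{-2sa}.
\]
There are at most $2^{sa}$ sets of size $a$. A union bound gives failure probability at most $\sum_{a\ge1}2^{-sa}\le2^{1-s}$.
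\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dig}]
We choose the points greedily, in the same way that distinguishing coordinates are chosen in~\cite{HMP01}. Fix a set $Y\subseteq\F$ of $2t$ points. By fast multipoint evaluation, compute $p[z]$ for all $z\in Y$ and all listed payloads $p$, in total time $\tO(\ell ms)$.

Call two distinct members of the same $P_u$ a \emph{confused pair} if they agree at all points chosen so far. Initially there are fewer than $m\ell^2$ confused pairs. Two distinct polynomials of degree less than $t$ agree on fewer than half of the points of $Y$. By averaging, some $z\in Y$ separates at least half of the confused pairs.

To find such a point, count for each $z\in Y$ the pairs that would remain confused, by sorting the triples consisting of $u$, the current digest and $p[z]$. This takes time $\tO(\ell m)$ per point, hence $\tO(\ell ms)$ per round. After $r=\lceil\log(m\ell^2)\rceil$ rounds, no confused pair remains.
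\end{proof}

\section{Proofs For Section~\ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
For each edge from a left vertex $u$ to a right vertex $v$, and each symbol in the list of $v$, put the component belonging to that edge into the list of $u$. Each left vertex receives at most $d\ell'$ candidates. Duplicates are removed by sorting.

Fix a word whose spread agrees with the lists on a set $A$ of at least $\alpha'N$ right vertices. Let $X$ be the set of left vertices with no edge to $A$. Every left vertex outside $X$ receives its correct symbol. By Fact~\ref{fact:ram} and the expander mixing lemma,
\[
\frac{d\,|A|\,|X|}{N}\le2\sqrt{d\,|A|\,|X|}.
\]
Hence $|X|\le4N^2/(d|A|)\le4N/(d\alpha')\le N/64$.
\end{proof}

\end{document}
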